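\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{declaration}[theorem]{Global Assumption}
\newtheorem*{glAss}{Global Assumption}
\newtheorem{notation}[theorem]{Notation}

\newlist{parts}{enumerate}{1}
\setlist[parts]{label=\alph*., ref=\alph*}
\newlist{assume}{enumerate}{1}
\setlist[assume]{label=\arabic*.}
\newlist{steps}{enumerate}{1}
\setlist[steps]{label=\arabic*$^\circ$}
\newenvironment{prooff}{\begin{proof}\hfill\begin{steps}}{\end{steps}\end{proof}}

\newcommand{\hod}{\mathrm{HOD}}
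\newcommand{\od}{\mathrm{OD}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\ps}{\mathscr{P}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\ord}{\mathrm{Ord}}
\newcommand{\otp}{\mathrm{otp}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\col}{\mathrm{Col}}
\newcommand{\hull}{\mathrm{Hull}}
\newcommand{\rest}{{\upharpoonright}}

\title{The GCH in $\hod$ under $\AD^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\hod$ satisfies the Generalized Continuum Hypothesis in every model of $\AD^+ + V=L(\ps(\R))$. The proof needs no smallness hypothesis and no fine structure. It follows that the axiom $V=\text{Ultimate-}L$ implies the GCH.
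\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the Result}

Except where a statement names another theory, our background theory is the following.

\begin{glAss}
We assume $\mathrm{ZF}+\AD^+ + V=L(\ps(\R))$.\qed
\end{glAss}

The $\hod$ of such a model is expected to be a canonical inner model. For $L(\R)$, Steel and Woodin confirmed this by representing $\hod$ below $\Theta$ as a direct limit of mice \cite{steel95,sw16}. Kasum \cite{kasum} then showed that above $\boldsymbol{\delta}^2_1$, the passage from a cardinal of $\hod$ to its successor is locally definable. His proof recovers the levels of $\hod$ from countable hulls, using the supercompactness measures on $\omega_1$.

The standard test of this expectation in arbitrary models is the conjecture that $\hod$ satisfies the GCH (see \cite[Conjecture 1]{steel17} and the questions in \cite{trang}). Descriptive set theory gives the GCH at countable cardinals, by an argument going back to Becker \cite{becker}. The full GCH has been obtained by fine-structural analysis, most notably in these cases.

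\begin{theorem}
$\hod$ satisfies the GCH under each of the following hypotheses.
\begin{parts}
\item $V=L(\R)$ \textup{(Steel, Woodin \cite{steel95,sw16})}.
\item No inner model containing $\R$ satisfies $\AD_\R+$``$\Theta$ is regular'' \textup{(Sargsyan, Trang \cite{sargsyan,trang})}.
\item $\AD_\R$ and Hod Pair Capturing hold \textup{(Steel \cite{steel23})}.\qed
\end{parts}
\end{theorem}

Each of these hypotheses limits the large cardinals of $\hod$. Some consequences of fine structure are known without any such limit. Woodin proved that $\hod$ satisfies the Ultrapower Axiom, and Goldberg and Sargsyan \cite{gs} extended this to $\hod_s$ for $s\in\ord^\omega$. We prove the conjecture in the same generality as Woodin's theorem.

\begin{main}
$\hod\models\mathrm{GCH}$.
\end{main}
\begin{proof}
See Section \ref{s:gch}.
\end{proof}

It is known that Woodin's axiom $V=\text{Ultimate-}L$ implies the Continuum Hypothesis \cite{woodin17}. We can now say more.

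\begin{corollary}
In $\ZFC$, the axiom $V=\text{Ultimate-}L$ implies the GCH.
\end{corollary}
\begin{proof}
The axiom provides a proper class of Woodin cardinals and reflects each true $\Sigma_2$ sentence to $\hod^{L(A,\R)}$ for some universally Baire $A$. Such a model $L(A,\R)$ satisfies $\AD^+$, and the failure of the GCH is $\Sigma_2$.
\end{proof}

\subsection{Notation}

We identify $\R$ with $\omega^\omega$. The collection of sets of reals of Wadge rank less than $\beta$ is denoted by $\Gamma_\beta$. The phrase ``$\od$ from $x$'' allows ordinals and the single parameter $x$, and $\hod_x$ is the corresponding inner model. The word ``countable'' refers to $V$ unless another model is named. Finite sequences of ordinals and formulas are coded by ordinals using G\"odel's pairing. We put
\[\vartheta:=\omega_1^{\hod}.\]

Let $\MM$ be the union of all transitive sets that are coded by Suslin, co-Suslin sets of reals, and let $\delta:=\MM\cap\ord$. The sets of reals in $\MM$ are exactly the Suslin, co-Suslin ones, and $\delta$ is the supremum of the Suslin cardinals. If $\delta<\Theta$, then $\delta$ is the largest Suslin cardinal and is measurable (see \cite{kkmw,jackson,larson}).

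\subsection{Prerequisites}

We use Wadge's Lemma, the Coding Lemma and the Second Periodicity Theorem \cite{mosch} freely. By the Coding Lemma and $\mathrm{DC}_\R$, we may make dependent choices among the subsets of a fixed ordinal below $\Theta$. Since wellordered unions of meager sets are meager, every ordinal-valued function on a Polish space is locally constant on a comeager set. The other results that we need are collected here.

\begin{theorem}[Woodin]\label{f:woodin}\hfill
\begin{parts}
\item\label{f:refl} $\MM\prec_{\Sigma_1}V$.
\item\label{f:LA} $\hod=L[A]$ for some $A\subseteq\Theta$.
\item\label{f:strong} If $\delta<\Theta$, then for every $\lambda<\Theta$ there is a normal measure $U$ on $\delta$ such that $j_U(\delta)>\lambda$ and $\ps(\lambda)\cap j_U(\hod)=\ps(\lambda)\cap\hod$.
\end{parts}
\end{theorem}
\begin{proof}
For \ref{f:refl}, see \cite[Theorem 1]{st}. For \ref{f:LA}, see \cite{larson,trang}. Part \ref{f:strong} is quoted from \cite[Section 2]{gs}; the case of $L(\R)$ is treated in \cite{kw}.
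\end{proof}

As noted in \cite{gs}, Woodin's proof of part \ref{f:strong} has not appeared in print for the case where $V$ is not constructible from its Suslin, co-Suslin sets. We use this part once, at the very end, to pass from the cardinals below $\delta$ to those in $[\delta,\Theta)$. Under $\AD_\R$, that interval is empty.

\begin{theorem}\label{f:meas}\hfill
\begin{parts}
\item \textup{(Harrington--Kechris \cite{hk}, Woodin \cite{woodin83})} For infinite $\theta<\delta$, there is a unique normal fine measure $\mu_\theta$ on the countable subsets of $\theta$. In particular, $\mu_\theta$ is $\od$ and projects to $\mu_\beta$ for infinite $\beta<\theta$.
\item \textup{(Kunen; see \cite{jackson,steel09})} Every ultrafilter on an ordinal below $\Theta$ is countably complete and $\od$. Every countably complete filter on such an ordinal extends to an ultrafilter.
\item \textup{(Kechris--Kleinberg--Moschovakis--Woodin \cite{kkmw})} The cardinals with the strong partition property are cofinal in $\Theta$.
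\item \textup{(Martin--Steel \cite{ms})} Every Suslin, co-Suslin set is homogeneously Suslin, via measures on an ordinal below $\Theta$.\qed
\end{parts}
\end{theorem}

All iteration trees in this paper are coarse. The length of each extender equals its strength and is inaccessible in the model from which the extender is taken. A tree is \emph{normal} iff the lengths increase and each extender is applied to the earliest possible model.

\begin{theorem}[Woodin; see {\cite[Section 10]{steel08}}]\label{f:capture}
Suppose that $A\subseteq\R$ is Suslin and co-Suslin. Then there are a countable transitive $N\models\ZFC$ with a Woodin cardinal $\delta^N$, an $(\omega_1+1)$-strategy for normal trees on $N$ below $\delta^N$, and a $\col(\omega,\delta^N)$-name $\tau\in N$ with the following property. If $i:N\to Q$ is a countable iteration by this strategy and $g\subseteq\col(\omega,i(\delta^N))$ is $Q$-generic, then $i(\tau)^g=A\cap Q[g]$.\qed
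\end{theorem}

\begin{theorem}\label{f:zfc}
Assume $\ZFC$.
\begin{parts}
\item \textup{(Silver \cite{silver})} The least cardinal at which the GCH fails is not a singular cardinal of uncountable cofinality.
\item \textup{(Shelah \cite{shelah94})} If $\eta$ is singular of cofinality $\omega$, then there is an increasing $\omega$-sequence of regular cardinals, cofinal in $\eta$, whose product has a scale of length $\eta^+$ modulo the finite sets.\qed
\end{parts}
\end{theorem}

\subsection{Outline of the Paper}

Section \ref{s:K} arranges $\hod$ below $\delta$ into levels $K_\beta$. Sections \ref{s:towers} and \ref{s:discrete} develop two descriptive set-theoretic tools, which Section \ref{s:real} combines into a condensation theorem for arbitrary countable hulls. Section \ref{s:sound} derives a comparison theorem from it. Section \ref{s:succ} computes the true cofinality of certain successor cardinals of $\hod$. The Main Theorem is proved in Section \ref{s:gch}.

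\subsection{Outline of the Proof}

A mouse satisfies the GCH at $\lambda$ because its sound levels projecting to $\lambda$ are lined up, so that each is determined by its version of $\lambda^+$. We prove a statement of this kind for certain Skolem hulls of the levels $K_\beta$.

To a countable set $X$ of ordinals we attach a set of reals, which lists the wellfounded towers made of measures with indices in $X$. We show that a $\Sigma_1$ property of this set and of the collapse of $X$, if true of almost every $X$, is true of \emph{every} $X$ that is closed under a suitable $\od$ function. Almost every $X$ can be read off from the Wadge ranks of the attached sets. Applying the same recipe to an arbitrary hull $X$, we get a canonical elementary embedding $k_X$ of $X$ into a possibly lower level of the hierarchy.

Next we compare two hulls $X,X'$ that agree up to a regular $\lambda$. Suppose that $X$ is realized at a lower level than $X'$. We prove that the ordinals of countable cofinality in $K_\beta$ form, in $V$, a countable union of discrete sets. This lets $X'$ see a cofinal subset of $\sup k_X[X\cap\lambda]$. With the help of a stationary partition of $\lambda$, it can then compute the theory of $X$. So any two of our hulls are lined up, and the GCH follows at regular cardinals.

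At a singular $\eta$ of cofinality $\omega$, the same argument works if cofinally many regular cardinals of $\hod$ below $\eta$ have countable cofinality in $V$. We show that this is so unless $\eta$ has the form $\kappa^{+\omega}$. In that last case, Shelah's scale lives on successors of regular cardinals, and it transfers the comparison at those regular cardinals up to $\eta$.

Several ingredients are borrowed. Realizing countable hulls in initial segments of the Wadge hierarchy is the idea behind Woodin's proof of the Ultrapower Axiom, as presented in \cite{gs}. Lemma \ref{l:flip} is the classical construction of measures on the Martin--Solovay tree \cite{kechris}, which appears in \cite{kms} as an upwards flipping function. The use of stationary partitions to determine an embedding is due to Solovay. Theorem \ref{t:sep} is a relative of the theorem of Steel and Woodin on the measurability of regular cardinals below $\Theta$ \cite{sw16}. The partial order in Section \ref{s:succ}, and the use there of a structure of limit height, are adapted from Poveda's proof of Sealing \cite{poveda}, although we do not use his theorem.

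\subsection{AI Disclosure}

This paper was produced by an AI system and has not been refereed.

\section{\texorpdfstring{A Hierarchy for $\hod$}{A Hierarchy for HOD}}\label{s:K}

Our $\Sigma_1$ formulas may always mention $\R$. Since $V$ satisfies Collection and $\MM\prec_{\Sigma_1}V$, the set $\MM$ is admissible.

Fix a large finite fragment of $\mathrm{ZF}$. A transitive model $m$ of this fragment is \emph{$\beta$-correct} iff $\R\in m$ and $\beta<\Theta^m$. Such an $m$ contains $\Gamma_\beta$, and by the Coding Lemma it contains all subsets of $\beta^{<\omega}$ and all countable sequences from $\beta$. For each $\beta<\delta$ there is a $\beta$-correct model in $\MM$. Hence a notion that is absolute to the $\beta$-correct models containing its arguments, for a suitable bound $\beta$, is $\Delta_1$ over $\MM$. Our claims about definability over $\MM$ are all verified in this way.

\begin{definition}\hfill
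\begin{parts}
\item A \emph{layer} is a set $L_\alpha(V_{\omega+1}\cup\Gamma_\gamma\cup\{\Gamma_\gamma\})$, where $\alpha\geq\omega$ and $\gamma\leq\Theta$.
\item $O$ is the class of all codes $\langle\alpha,\gamma,\varphi,a\rangle$ such that the layer given by $\alpha,\gamma$ satisfies $\varphi[a]$, where $a$ is a finite sequence of its ordinals.
\item $K_\beta:=(L_\beta[O],\in,O\cap\beta)$ and $K:=K_\delta$. We give $K$ its order of constructibility.
\item $Z$ is the set of all $\beta<\delta$ such that $K_\beta\models\ZFC^-$.
\item A $\Sigma_1$ statement about ordinals is \emph{recorded below $\beta$} iff some element of $O\cap\beta$ says that it holds in a layer.\qed
\end{parts}
\end{definition}

A family of sets of reals equals $\Gamma_\gamma$ iff it is closed under complements and continuous preimages and its Wadge order has height $\gamma$. So being a layer is $\Sigma_1$, and $\beta\mapsto K_\beta$ is $\Sigma_1$ over $\MM$. Recorded statements are true, and being recorded below a limit $\beta$ is a first-order property over $K_\beta$.

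\begin{lemma}\label{l:K}\hfill
\begin{parts}
\item Every true $\Sigma_1$ statement about ordinals less than $\delta$ is recorded below $\delta$.
\item $Z$ is cofinal in $\delta$.
\item In $\hod$, $\delta$ is a strong limit cardinal and the universe of $K$ is $H(\delta)$.
\end{parts}
\end{lemma}
\begin{prooff}
\item A true $\Sigma_1$ statement holds in a layer, as $V=L(\ps(\R))$. By $\Sigma_1$-elementarity, it holds in a layer belonging to $\MM$.
\item If $\beta<\Theta$ is regular and uncountable, then $K_\beta\models\ZFC^-$. Such $\beta$ are cofinal in $\Theta$, so $Z$ is cofinal in $\delta$ by $\Sigma_1$-elementarity.
\item Let $\xi<\delta$. There is no $\delta$-sequence of distinct subsets of $\xi$: either $\delta$ is measurable, or $\delta=\Theta$ and $\ps(\xi)$ is an image of $\R$. An $\od$ set $a\subseteq\xi$ is definable from ordinals over a layer. Since $a\in\MM$, we may take the layer in $\MM$, and then $a\in K$. The levels in $Z$ decode the rest of $H(\delta)^{\hod}$.
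\end{prooff}

For $\theta\in Z$, the order of $K_\theta$ has type $\theta$, so any $Y\prec K_\theta$ is determined by $Y\cap\theta$. We say that \emph{almost every} $Y\prec K_\theta$ has a property iff the corresponding sets $Y\cap\theta$ form a set in $\mu_\theta$.

\begin{lemma}\label{l:full}
Suppose that $\theta\in Z$ and that $a$ and $\ps(a)\cap\hod$ belong to $K_\theta$. Then for almost every $Y\prec K_\theta$, each subset of $a\cap Y$ which is $\od$ from $Y$ has the form $A\cap Y$, where $A\in Y$.
\end{lemma}
\begin{proof}
Otherwise, for almost every $Y$, let $A_Y$ be the least counterexample. The set $A$ of all $x\in a$ that belong to almost every $A_Y$ is $\od$, so $A\in K_\theta$. By fineness and normality, $A\in Y$ and $A_Y=A\cap Y$ for almost every $Y$, a contradiction.
\end{proof}

\section{Towers of Measures}\label{s:towers}

A \emph{tower over} $\gamma<\Theta$ is a sequence $(U_n:1\leq n<\omega)$ such that $U_n$ is an ultrafilter on $\gamma^n$ and $U_{n+1}$ projects to $U_n$. It is \emph{wellfounded} iff every choice of sets $A_n\in U_n$ has a \emph{thread}, i.e.\ an $x\in\gamma^\omega$ with $x\rest n\in A_n$ for all $n$.

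\begin{definition}\hfill
\begin{parts}
\item An ordinal $\xi$ is an \emph{index} of an ultrafilter $U$ on $\gamma^n$ iff $\gamma\leq\xi$ and $\xi$ codes a definition of $U$ from ordinals over a layer.
\item $\WF$ is the set of all $x\in\delta^\omega$ which list indices of the members of a wellfounded tower.
\item For $g\in\delta^\omega$, we put $\WF_g:=\{x\in\R: g\circ x\in\WF\}$.
\item For nonempty countable $\rho\subseteq\delta$, $\|\rho\|$ is the Wadge rank of $\WF_g$, where $g$ is any enumeration of $\rho$.\qed
\end{parts}
\end{definition}

The rank $\|\rho\|$ does not depend on $g$, and it is monotone in $\rho$.

\begin{lemma}\label{l:flip}
Suppose that $\theta<\delta$ is infinite. Then $\WF\cap\theta^\omega$ and $\theta^\omega\setminus\WF$ are projections of $\od$ trees.
\end{lemma}
\begin{prooff}
\item\label{st:ms} A tower $(U_n)$ over $\gamma$ is illfounded iff there are ordinals $a_n<j_{U_n}(\gamma^+)$ such that $a_{n+1}<j_{n,n+1}(a_n)$ for all $n$, where $j_{n,n+1}$ is the natural map between the ultrapowers. This gives an $\od$ tree for $\theta^\omega\setminus\WF$. To get one for $\WF\cap\theta^\omega$, it suffices to find an $\od$ operation $U\mapsto U^*$ on the ultrafilters with indices below $\theta$ which takes towers to towers and exchanges wellfoundedness with illfoundedness.

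\item Let $\kappa>\theta^+$ be the least cardinal with the strong partition property. A function from a wellorder into $\kappa$ has the \emph{correct type} iff it is increasing, discontinuous everywhere and of uniform cofinality $\omega$. Partitions of such functions into two pieces have homogeneous clubs \cite{jackson}.

\item Let $U$ be an ultrafilter on $\gamma^n$, with projections $U_1,\dots,U_n=U$. Give $D_n:=\gamma^1\cup\dots\cup\gamma^n$ the Kleene--Brouwer order. Put $B\in U^*$ iff there is a club $C\subseteq\kappa$ such that
\[([f\rest\gamma^1]_{U_1},\dots,[f\rest\gamma^n]_{U_n})\in B\]
for all $f:D_n\to C$ of the correct type. Then $U^*$ is an ultrafilter, and the operation respects projections. The ordinals that occur, as $U$ and $f$ vary, form an image of $\R$ which is contained in $\sup_U j_U(\kappa)<\Theta$. So towers go to towers.

\item Suppose that $(U_n)$ is wellfounded. Let $B_n\in U_n^*$ be the set of all tuples arising from functions of the correct type. Suppose that these sets have a thread, and let $f_n$ represent its first $n$ entries. Then
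\[f_{n+1}(s)<f_{n+1}(s\rest n)=f_n(s\rest n)\]
for $U_{n+1}$-almost all $s$. A thread through these sets yields a descending sequence of ordinals. So $(U_n^*)$ is illfounded.

\item Suppose that $(U_n)$ is illfounded. Fix a wellfounded tree $T$ on $\gamma$ with $T\cap\gamma^n\in U_n$ for all $n$. Let $B_n\in U_n^*$ be given, and let one club $C$ witness this for all $n$. Let $C'$ be the club of all $\xi\in C$ such that for each $\zeta<\xi$, the first $\theta^+$ elements of $C$ above $\zeta$ are bounded below $\xi$. Choose $F:T\to C'$ of the correct type with respect to the Kleene--Brouwer order.

\item Extend $F\rest(T\cap D_n)$ to $f:D_n\to C$ by recursion, sending each $s\notin T$ to the $\omega$-th element of $C$ above the supremum of the earlier values. Since $F$ is discontinuous and takes values in $C'$, the function $f$ has the correct type. Hence $([F\rest\gamma^n]_{U_n})_n$ is a thread through the sets $B_n$, and $(U_n^*)$ is wellfounded.
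\end{prooff}

\begin{lemma}\label{l:cofinal}
A set of reals belongs to $\MM$ iff it is Wadge reducible to $\WF_g$ for some $\theta<\delta$ and $g\in\theta^\omega$.
\end{lemma}
\begin{proof}
Each such $\WF_g$ is Suslin and co-Suslin by Lemma \ref{l:flip}. Conversely, a set of reals $A\in\MM$ has a homogeneity system over some $\gamma<\Theta$, and its measures have indices because they are $\od$. The existence of such a system of indices is a $\Sigma_1$ fact about $A$, as it can be verified in a $\gamma$-correct model. So there is such a system in $\MM$.
\end{proof}

\begin{definition}
Suppose that $0<\beta<\delta$ and that $\A$ is an $\od$ structure in a finite language whose universe includes $\beta$.
\begin{parts}
\item For $g\in\beta^\omega$, the real $t_g$ is the theory of $(\A,g(0),g(1),\dots)$. The \emph{code} of $g$ is $\mathrm{cd}(g):=(t_g,\WF_g)$.
\item For $g\in\delta^\omega$, the sequence $g^\beta$ results from replacing all entries $\geq\beta$ by $0$.\qed
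\end{parts}
\end{definition}

\begin{proposition}\label{p:trees}
Suppose that
\begin{assume}
\item $\beta$ and $\A$ are as in the previous definition,
\item $\psi(v,w)$ is a $\Sigma_1$ formula,
\item $m\in\MM$ is transitive and $\R\in m$.
\end{assume}
Then there are $\theta\in(\beta,\delta)$, a countable $\rho\subseteq\theta$, and an $\od$ assignment of a tree $T_\sigma$ on $\sigma\times\omega\times\ord$ to each countable $\sigma\subseteq\theta$, with the following properties.
\begin{parts}
\item If $(g,r)\in p[T_\sigma]$, then $\psi(\mathrm{cd}(g^\beta),w_{g,r})$ holds, for a set $w_{g,r}$ which is uniformly definable from $g$ and $r$.
\item If $\rho\subseteq\sigma$, $g$ enumerates $\sigma$ and $m\models\exists w\,\psi(\mathrm{cd}(g^\beta),w)$, then $(g,r)\in p[T_\sigma]$ for some $r$.
\end{parts}
\end{proposition}
\begin{prooff}
\item By Lemma \ref{l:cofinal}, choose $\theta$ and $\rho$ so that a set of reals coding $m$ reduces to $\WF_g$ whenever $\rho\subseteq\ran(g)$.

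\item Call a subset of $\sigma^\omega\times\R^n$ \emph{$\sigma$-Suslin} iff it is the projection of a tree which is $\od$ from $\sigma$. These relations are closed under conjunction, disjunction, recursive substitution and $\exists^\R$. They are also closed under $\forall^\R$, since the Second Periodicity Theorem defines the new scale explicitly from the old one.

\item By Lemma \ref{l:flip}, the relations ``$x\in\WF_g$'', ``$x\in\WF_{g^\beta}$'' and ``$n\in t_{g^\beta}$'' are $\sigma$-Suslin, as are their negations. Hence so is every relation between $g$ and $r$ which is expressed by a first-order formula over $(V_{\omega+1},\in,\WF_g,\WF_{g^\beta},t_{g^\beta})$.

\item This applies to the following statement. The real $r$ codes a real $x$ and two continuous functions. The preimages of $\WF_g$ under these functions define a wellfounded extensional structure on a quotient of $\R$. The transitive collapse of this structure contains $\R$ and $\mathrm{cd}(g^\beta)$, and it satisfies $\psi(\mathrm{cd}(g^\beta),w)$ for the element $w=w_{g,r}$ named by $x$.

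\item Let $T_\sigma$ be the least tree, $\od$ from $\sigma$, for this statement. The first property holds because $\psi$ is upwards absolute. The second holds by the choice of $\rho$.
\end{prooff}

The next theorem lets us pass from almost every hull to every hull.

\begin{theorem}\label{t:transfer}
Suppose that
\begin{assume}
\item $\beta$, $\A$ and $m$ are as in Proposition \ref{p:trees}, with $\beta$ infinite,
\item $\psi(v)$ is a $\Sigma_1$ formula,
\item for $\mu_\beta$-almost all $\sigma$, we have $m\models\psi(\mathrm{cd}(g))$ for all enumerations $g$ of $\sigma$.
\end{assume}
Then there are $\theta\in(\beta,\delta)$ and a function $G:\omega\times\theta^{<\omega}\to\theta^{<\omega}$ in $K$ with the following property. If $\tau\subseteq\theta$ is countable, contains $0$ and is closed under $G$, then $\psi(\mathrm{cd}(g))$ holds for some enumeration $g$ of $\tau\cap\beta$.
\end{theorem}
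\begin{prooff}
\item Take $\theta$ and $T_\sigma$ from Proposition \ref{p:trees}. For $\mu_\theta$-almost all $\sigma$ and comeager many $g\in\sigma^\omega$, the section of $T_\sigma$ at $g$ has a branch. Let $b^\sigma_g$ be the leftmost one.

\item Say that $s\in\sigma^{<\omega}$ \emph{decides $n$ at $\sigma$} iff $\lh(s)\geq n$ and $b^\sigma_g\rest n$ has one value for comeager many $g\supseteq s$. Such $s$ are dense in $\sigma^{<\omega}$.

\item Let $R_n$ consist of all $s\in\theta^{<\omega}$ that decide $n$ at almost every $\sigma$. By normality, $R_n$ is dense in $\theta^{<\omega}$. Let $G(n,s)$ be the least extension of $s$ in $R_n$. Then $G$ is $\od$, so $G\in K$.

\item Given $\tau$, build an enumeration $g$ of $\tau$ which has an initial segment $s_n\in R_n$ for every $n$. By countable completeness, there is one $\sigma\supseteq\tau$ at which each $s_n$ decides $n$. The decided values cohere and form a branch through the section of $T_\sigma$ at $g$. So $\psi(\mathrm{cd}(g^\beta))$ holds.
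\end{prooff}

\section{Ordinals of Countable Cofinality}\label{s:discrete}

A set of ordinals is \emph{discrete} iff it contains none of its limit points.

\begin{lemma}\label{l:tree}
Assume $\ZFC$. Suppose that $Q$ is the last model of a normal iteration tree on a countable transitive model of $\ZFC$, and that $\zeta$ is an ordinal of $Q$. Then $\{\varepsilon<\zeta:\mathrm{cf}^Q(\varepsilon)=\omega\}$ is a countable union of discrete sets.
\end{lemma}
\begin{prooff}
\item Let $N_\alpha$, $E_\alpha$ and $i_{\xi,\alpha}$ be the models, extenders and embeddings of the tree. Put $\lambda_\alpha:=\sup_{\xi<\alpha}\lh(E_\xi)$. Every element of $N_\alpha$ has the form $i_{0,\alpha}(f)(a)$, where $f\in N_0$ and $a\in\lambda_\alpha^{<\omega}$. The map $i_{\xi,\alpha}$ is the identity on $\lambda_\xi$. For $\xi<\alpha$, the models $N_\xi$ and $N_\alpha$ agree below rank $\lh(E_\xi)$.

\item We show by induction on $\alpha$ that if $\nu$ is regular in $N_\alpha$ and has uncountable cofinality, then the ordinals of $N_\alpha$-cofinality $\omega$ are nonstationary in $\nu$.

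\item We have $\nu\leq\lambda_\alpha$. Otherwise, the sets $i_{0,\alpha}(f)[\lambda_\alpha^{<\omega}]\cap\nu$ would be countably many bounded sets covering $\nu$. If $\nu\leq\lh(E_\xi)$ for some $\xi<\alpha$, then $\nu$ is regular in $N_\xi$ and the inductive hypothesis applies. So assume that $\alpha$ is a limit and $\nu=\lambda_\alpha$.

\item For club many limit $\xi$ on the branch to $\alpha$, we have $\nu=i_{\xi,\alpha}(\nu_\xi)$ for some $\nu_\xi$, and
\[i_{0,\alpha}(f)[\lambda_\xi^{<\omega}]\cap\nu\subseteq\lambda_\xi\quad\text{for all }f\in N_0.\]
For such $\xi$, the map $i_{\xi,\alpha}$ sends $\nu_\xi$ into $\lambda_\xi$. It follows that $\nu_\xi=\lambda_\xi$ is its critical point, and so $\lambda_\xi$ is inaccessible in $N_\alpha$. These $\lambda_\xi$ form a club in $\nu$, which completes the induction.

\item Let $S$ be the set in the statement. Passing to $Q$-cofinalities, we see that every limit $\zeta'\leq\zeta$ has a closed cofinal subset which contains $0$ and misses $S$. (If $\zeta'$ has countable cofinality, use successor ordinals.) As in \cite{el}, we now decompose $S\cap\zeta'$ by induction on $\zeta'$. At a limit, decompose $S$ within each interval between consecutive points of the closed set, and unite the $n$-th pieces for each $n$.
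\end{prooff}

\begin{definition}
Suppose that $\beta<\Theta$.
\begin{parts}
\item $S_\beta$ is the set of all ordinals that have cofinality $\omega$ in $K_\beta$.
\item For $\varepsilon\in S_\beta$, $\ell_\varepsilon$ is the first increasing cofinal map $\omega\to\varepsilon$ in $L[O]$.
\item A \emph{separation} of $S\subseteq S_\beta$ is a function $h:S\to\omega$ such that $\varepsilon\leq\ell_{\varepsilon'}(n)$ whenever $\varepsilon<\varepsilon'$ and $h(\varepsilon)=h(\varepsilon')=n$.\qed
\end{parts}
\end{definition}

A partition of $S$ into discrete sets $S^i$ gives a separation. Send $\varepsilon\in S^i$ to a code $\langle i,n\rangle\geq n$, where $n$ is least such that $S^i$ misses the interval $(\ell_\varepsilon(n),\varepsilon)$.

\begin{theorem}\label{t:sep}
Suppose that $\beta<\delta$. Then $S_\beta$ has a separation.
\end{theorem}
\begin{prooff}
\item Fix a surjection $\phi:\R\to\beta$ in $\MM$. Let $A\in\MM$ code the relations $\phi(x)\leq\phi(y)$, $\phi(x)\in S_\beta$ and $\ell_{\phi(x)}(n)=\phi(y)$. Take $N$, a strategy and $\tau$ for $A$ from Theorem \ref{f:capture}. Fix a real $z$ coding $N$ and a wellorder in $N$ of its extenders below $\delta^N$.

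\item For a Turing degree $d$, let $\T_d$ be Woodin's genericity iteration for all reals recursive in $d$ at once (cf.\ \cite[Section 7.2]{steel10}). At each step, consider the extenders inducing an axiom of the extender algebra which is false of one of these reals. Minimize the length, then the Mitchell rank, and use the first remaining extender. The usual argument shows that this produces a countable normal tree, and no choices are involved. Let $Q$ be its last model and $\mathbb P$ the image of $\col(\omega,\delta^N)$. Every real recursive in $d$ lies in a $\mathbb P$-generic extension of $Q$.

\item Let $D$ be the set of all $\phi(x)$ for $x$ in such extensions. We claim that the transitive collapse of $D$, with the restrictions of $S_\beta$ and of the relation $\ell_\varepsilon(n)=\xi$, belongs to $Q$.

Call a pair $(p,\dot x)$ \emph{stable} iff $(p,p)$ forces in $\mathbb P\times\mathbb P$ that the two interpretations of $\dot x$ have the same $\phi$-value. This is expressed in $Q$ by the image of $\tau$. For a stable pair, $\phi(\dot x^g)$ is the same for all generic $g\ni p$, as one sees by comparing two generics with a third that is mutually generic with each. For every name $\dot x$ for a real, the conditions $p$ making $(p,\dot x)$ stable are dense, because $g\mapsto\phi(\dot x^g)$ is locally constant on a comeager set. So $D$ is the set of values of stable pairs. The model $Q$ computes the relations between these values by forcing with $\mathbb P\times\mathbb P$, and the claim follows.

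\item Let $S^d$ be the set of all $\varepsilon\in D\cap S_\beta$ with $\ran(\ell_\varepsilon)\subseteq D$. The collapse of $D$ takes these to ordinals of $Q$-cofinality $\omega$. Apply Lemma \ref{l:tree} in $L[z,\T_d]$, where $\T_d$ is coded canonically by a set of ordinals, and take the first decomposition in that model. This defines a separation $h_d$ of $S^d$, uniformly in $d$.

\item Each $\varepsilon\in S_\beta$ belongs to $S^d$ on a cone. Let $h(\varepsilon)$ be the value of $h_d(\varepsilon)$ on a cone. Any two values of $h$ agree with those of a single $h_d$, so $h$ is a separation.
\end{prooff}

A separation need not be $\od$. We can regain definability by allowing more pieces.

\begin{proposition}\label{p:discrete}
Suppose that $\beta<\delta$. Then there are $\beta_1\in(\beta,\delta)$ and a countable $\rho\subseteq\beta_1$ with the following property. For every countable $\sigma$ with $\rho\subseteq\sigma\subseteq\beta_1$, there is a function $F:S_\beta\to\otp(\sigma)^{<\omega}$ which has discrete fibers and is $\od$ from $\sigma$.
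\end{proposition}
\begin{prooff}
\item Choose $\beta'\in(\beta,\delta)$ and a countable $\rho'\subseteq\beta'$ with $\|\rho'\|\geq\beta$. Let $\psi((t,B),w)$ be the $\Sigma_1$ formula saying that $w$ is a separation of $S_\zeta$, where $\zeta$ is the Wadge rank of $B$.

\item By Theorem \ref{t:sep} and admissibility, one $m\in\MM$ satisfies $\exists w\,\psi(\mathrm{cd}(g),w)$ for all $g\in(\beta')^\omega$. Here we take $\A=(\beta',<)$. Let $\beta_1$, $\rho$ and $T_\sigma$ be given by Proposition \ref{p:trees}. We may assume that $\rho'\cup\omega\subseteq\rho$.

\item For an enumeration $g$ of $\sigma$, the leftmost branch of the section of $T_\sigma$ at $g$ gives a separation of some $S_\zeta$ with $\zeta\geq\beta$. Let $h_g$ be its restriction to $S_\beta$. The map $g\mapsto h_g$ is $\od$ from $\sigma$.

\item For $\varepsilon\in S_\beta$, take the least $(n,s)\in\omega\times\sigma^{<\omega}$ such that $h_g(\varepsilon)=n$ for comeager many $g\supseteq s$. Let $F(\varepsilon)$ be the image of $n^\frown s$ under the collapse of $\sigma$. If $\varepsilon<\varepsilon'$ both receive $(n,s)$, then $h_g(\varepsilon)=h_g(\varepsilon')=n$ for some $g$, so $\varepsilon\leq\ell_{\varepsilon'}(n)$. Thus the fibers of $F$ are discrete.
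\end{prooff}

\section{Realizing Hulls}\label{s:real}

\begin{definition}
A \emph{hull} is a countable $X\subseteq K$ which is the union of a chain of sets, each an elementary substructure of $K_\gamma$ for some limit $\gamma$. Its transitive collapse is denoted by $M_X$.\qed
\end{definition}

A hull need not belong to $\hod$. If $X$ is a hull and $\beta\in X$, then $X\cap K_\beta\prec K_\beta$.

For $\omega\leq\beta<\delta$, let $u(\beta)$ be the least $\beta'>\beta$ such that $\|\rho\|<\beta'$ for all countable $\rho\subseteq\beta$ and $\|\rho\|\geq\beta$ for some countable $\rho\subseteq\beta'$. By Lemma \ref{l:cofinal} and admissibility, $u(\beta)<\delta$. Define a continuous sequence by
\[\gamma_0:=\omega,\qquad \gamma_{\xi+1}:=\sup_{n<\omega}u^n(\gamma_\xi).\]
The sequence $(\gamma_\xi:\xi<\delta)$ is $\Sigma_1$ over $\MM$ and takes values below $\delta$.

\begin{definition}
Suppose that $X$ is a hull and that $\xi\in X$ is an ordinal. Then $k_X(\xi)$ is the ordinal $\xi'$, if there is one, such that
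\[\sup\{\|X\cap\beta\|:\beta\in X,\ 0<\beta<\gamma_{\xi+1}\}=\gamma_{\xi'+1}.\]
\qed
\end{definition}

Note that $k_X$ is $\od$ from $X$ and that $k_X(\xi)\leq\xi$.

\begin{definition}\label{d:real}
Suppose that $X$ is a hull and $\beta\in X\cap Z$. Then $X$ is \emph{realized at} $\beta$ iff the following hold.
\begin{parts}
\item\label{r:elem} $k_X$ is defined on $X\cap(\beta+1)$, and its restriction to $X\cap\beta$ extends to an elementary embedding of $X\cap K_\beta$ into $K_{k_X(\beta)}$.
\item\label{r:cof} If $\xi\in X\cap\beta$ has cofinality $\omega$ in $V$, then $k_X(\xi)=\sup k_X[X\cap\xi]$.
\item\label{r:full} There are an ordinal $\Xi\in M_X$ with $\Xi\geq\otp(X\cap\beta)$ and a function $F:S_{k_X(\beta)}\to\Xi^{<\omega}$ such that $F$ has discrete fibers, $F$ is $\od$ from $X$, and every subset of $\Xi^{<\omega}$ which is definable with parameters over $(K_{k_X(\beta)},F)$ belongs to $M_X$.\qed
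\end{parts}
\end{definition}

The extension in part \ref{r:elem} sends the $\xi$-th element of $K$ to the $k_X(\xi)$-th one. So it does not depend on $\beta$, and we denote it by $k_X$ as well.

\begin{theorem}\label{t:real}
There is a $\Sigma_1$ relation ``$c$ is a certificate for $\beta$'' such that for all $\beta\in Z$,
\begin{parts}
\item some $c\in K$ is a certificate for $\beta$,
\item every hull containing a certificate for $\beta$ is realized at $\beta$.
\end{parts}
\end{theorem}
\begin{prooff}
\item Fix $\beta\in Z$, and take $\beta_1$ and $\rho$ from Proposition \ref{p:discrete}. There is a layer over which, for every $\sigma$ as in that proposition, a suitable $F$ is definable from $\sigma$ and ordinals. By $\Sigma_1$-elementarity, fix such a layer in $\MM$. Let $F_\sigma$ be the first suitable function so definable.

\item Choose $\theta\in Z$ above $\gamma_{\beta_1+1}$ with $\ps(\beta_1^{<\omega})\cap\hod\in K_\theta$. Let $\A$ be $K_\theta$ expanded by the constants $\beta$ and $\beta_1$, the function $\xi\mapsto\gamma_{\xi+1}$ on $\beta_1$, and the set of ordinals that have cofinality $\omega$ in $V$.

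\item\label{st:psi} Consider the following property of $g\in\theta^\omega$. There is an $X\prec\A$ with $\ran(g)=X\cap\theta$, the map $k_X$ is defined on $X\cap\beta_1$, and $X$ is realized at $\beta$, with $\Xi=\otp(X\cap\beta_1)$ and with an $F$ that is definable over a layer from $k_X[X\cap\beta_1]$ and ordinals.

This property has the form $\psi(\mathrm{cd}(g))$, for a $\Sigma_1$ formula $\psi$ which does not depend on $\beta$. Indeed, $t_g$ tells whether $X$ exists and determines its collapse, with all the predicates of $\A$. The values of $k_X$ are computed from $t_g$ and the Wadge ranks of parts of $\WF_g$. The rest asserts the existence of a level of $K$, a layer and a function $F$ with properties that can be checked in any large enough transitive model.

\item Let $E$ be the set of all $Y\cap\theta$, where $Y\prec\A$ is countable and
\begin{enumerate}[label=(\roman*)]
\item $\rho\subseteq Y$,
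\item $k_Y$ is the identity on $Y\cap\beta_1$,
\item $Y$ is cofinal in each of its ordinals of cofinality $\omega$,
\item $M_Y$ contains every subset of $\otp(Y\cap\beta_1)^{<\omega}$ which is definable with parameters over $(K_\beta,F_{Y\cap\beta_1})$.
\end{enumerate}
Every enumeration of a member of $E$ has the property in \ref{st:psi}.

\item We have $E\in\mu_\theta$. For a fixed $\xi$, the definition of $u$ provides a countable set such that $k_Y(\xi)=\xi$ for all $Y$ including it. So (ii) holds almost everywhere by normality. The same argument gives (iii). Clause (iv) follows from Lemma \ref{l:full}, since the sets in question are $\od$ from $Y$.

\item The definition of $E$ is $\Delta_1$ over $\MM$, so $E\in\MM$. By admissibility, one $m\in\MM$ satisfies $\psi(\mathrm{cd}(g))$ for all enumerations $g$ of members of $E$. Let $G$ be given by Theorem \ref{t:transfer}, applied with $\theta$ in the role of $\beta$.

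\item Declare a tuple $(\beta,\beta_1,\theta,G)$ to be a certificate for $\beta$ iff $\beta<\beta_1$, $\gamma_{\beta_1+1}<\theta$, $K_\theta\models\ZFC^-$, and $G$ satisfies the conclusion of Theorem \ref{t:transfer} for $\psi$ and the structure $\A$ determined by $\beta,\beta_1,\theta$. This is $\Sigma_1$, because it holds iff it holds in some model that is correct up to the ordinal on which $G$ acts. We have shown that a certificate exists in $K$.

\item If a hull $X$ contains a certificate, then $X$ is closed under $G$. So some enumeration of $X\cap\theta$ has the property in \ref{st:psi}. Hence $X\cap K_\theta$ is realized at $\beta$, and so is $X$.
\end{prooff}

We recover a known fact as a first application.

\begin{corollary}\label{c:ch}
$\hod\models\mathrm{CH}$.
\end{corollary}
\begin{proof}
Let $r\in K_\beta$ be a real, where $\beta\in Z$. Take a hull $X$ which is countable in $\hod$ and contains $r$ and a certificate for $\beta$. Then $r=k_X(r)\in K_{k_X(\beta)}$, and all reals of that level lie in $M_X$. So in $\hod$, only countably many reals precede $r$ in the order of $K$.
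\end{proof}

\begin{definition}
$C$ is the set of all limit points $\gamma<\delta$ of $Z$ such that for each $\beta\in Z\cap\gamma$, there is a $\xi<\gamma$ for which the statement ``the $\xi$-th element of $K$ is a certificate for $\beta$'' is recorded below $\gamma$. Its increasing enumeration is denoted by $(c_\iota)$.\qed
\end{definition}

The set $C$ is closed, and by admissibility it has order type $\delta$. Whether $\gamma\in C$ is a first-order property of $K_\gamma$. Hence every level in $Z\cup C$ defines its part of the sequence $(c_\iota)$ correctly.

\section{Comparing Sound Hulls}\label{s:sound}

From now on, cardinals, regularity, successors, stationarity and the sets $H(\kappa)$ are those of $\hod$, unless another model is named.

\begin{declaration}\label{a:eta}
In this section, we fix
\begin{assume}
\item a cardinal $\eta\in[\vartheta,\delta)$ below which $\hod$ satisfies the GCH,
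\item a sequence $(\lambda_n:n<\omega)\in\hod$ of regular cardinals in $[\vartheta,\eta]$.
\end{assume}
We put $q:=(H(\eta^{++}),\eta,(\lambda_n)_n)$. We let $s_n:\lambda_n\to\lambda_n$ be the first function in $K$ that takes each value on a stationary set of ordinals of cofinality $\omega$.\qed
\end{declaration}

\begin{definition}
A cardinal $\lambda$ is \emph{rigid} iff one of the following holds:
\begin{parts}
\item $\lambda=\lambda_n$ for some $n$, in which case we put $I_\lambda:=\{n\}$ for the least such $n$;
\item $\lambda=\eta$ is singular, $\eta=\sup_n\lambda_n$, and each $\lambda_n$ is above $\vartheta$ and has cofinality $\omega$ in $V$, in which case we put $I_\lambda:=\omega$.\qed
\end{parts}
\end{definition}

The following hulls replace the sound levels of a mouse. Their height is chosen so that it determines their parameter.

\begin{definition}
Suppose that $y\in\ps(\eta)\cap\hod$ and that $\lambda$ is $\eta$ or one of the $\lambda_n$. Let $p_y$ be the position of $(q,y)$ in the order of $K$. For $j<\vartheta$, put
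\[\beta^y_j:=c_{\vartheta\cdot p_y+j+1},\qquad X^y_j(\lambda):=\hull^{K_{\beta^y_j}}(\lambda\cup\{p_y\}).\]
We then define
\begin{parts}
\item $X^y(\lambda):=\bigcup_{j<\vartheta}X^y_j(\lambda)$,
\item $\alpha^y(\lambda):=X^y(\lambda)\cap\lambda^+$,
\item $T^y(\lambda):=\{\langle j,\varphi,a\rangle: j<\vartheta,\ a\in\lambda^{<\omega},\ K_{\beta^y_j}\models\varphi[a,p_y]\}\subseteq\lambda$.\qed
\end{parts}
\end{definition}

\begin{lemma}\label{l:sound}
Suppose that $y,z\in\ps(\eta)\cap\hod$ and that $\lambda$ is as in the previous definition.
\begin{parts}
\item If $i<j$, then $X^y_j(\lambda)$ contains $K_{\beta^y_i}$, the set $X^y_i(\lambda)$ and a map of $\lambda$ onto that set.
\item $\alpha^y(\lambda)$ is an ordinal less than $\lambda^+$, and $H(\lambda)\subseteq X^y_0(\lambda)$.
\item If $T^y(\lambda)=T^z(\lambda)$, then $y\cap\lambda=z\cap\lambda$.
\item If $T^y(\lambda)\in X^z(\lambda)$, then $\alpha^y(\lambda)<\alpha^z(\lambda)$.
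\end{parts}
\end{lemma}
\begin{proof}
The sets $q$, $y$, $\vartheta$ and $\lambda$ are definable from $p_y$, and $\beta^y_i$ is definable from $p_y$ and $i$. Together with $|H(\lambda)|=\lambda$, this gives the first three parts. For the last, $\alpha^y(\lambda)$ is the supremum of the types of the wellorders of $\lambda$ described by $T^y(\lambda)$. So it is definable from $T^y(\lambda)$ in $H(\eta^{++})$.
\end{proof}

To compare two of these hulls, we make them countable.

\begin{notation}\label{n:setup}
Fix a rigid $\lambda$ and $y,z\in\ps(\eta)\cap\hod$. Take a large $\theta\in Z$ and a countable $Y\prec K_\theta$ which includes $\vartheta$, contains $p_y$ and $p_z$, and satisfies the conclusion of Lemma \ref{l:full} for $a=\eta$. Write $\bar x$ for the image of $x\in Y$ under the collapse of $Y$. We put
\[W:=\hod_Y,\quad X:=X^y(\lambda)\cap Y,\quad X':=X^z(\lambda)\cap Y,\quad k:=k_X,\quad k':=k_{X'}.\]
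For $\xi\in Y\cap\lambda$, we put $e(\bar\xi):=k(\xi)$ and $e'(\bar\xi):=k'(\xi)$.\qed
\end{notation}

\begin{lemma}\label{l:setup}\hfill
\begin{parts}
\item $X$ and $X'$ are hulls, realized at all of their elements in $Z$. In particular, $k$ and $k'$ are total.
\item $k$ and $k'$ are the identity on $\vartheta+1$, and $k(\beta^y_j)=c_{\vartheta\cdot k(p_y)+j+1}$ for all $j<\vartheta$. The same formula holds for $k'$ and $z$.
\item\label{su:W} $W$ contains $e$, $e'$ and $M_{X'}$. In $W$, each $\bar\lambda_n$ is regular and $\bar s_n$ takes each value on a stationary set of ordinals of cofinality $\omega$.
\item $e$ and $e'$ are continuous at the ordinals of $W$-cofinality $\omega$.
\item\label{su:correct} $M_{X'}$ agrees with $W$ on the regularity of ordinals $\leq\bar\lambda$ and on the stationarity of its own subsets of $\bar\lambda_n$, for $n\in I_\lambda$.
\end{parts}
\end{lemma}
\begin{prooff}
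\item $X$ is the union of the sets $X^y_j(\lambda)\cap Y\prec K_{\beta^y_j}$. Since $\beta^y_j\in C$, it contains a certificate for each of its elements in $Z$. The same goes for $X'$.
\item Each $j<\vartheta$ is coded by a real in $X$, so $k(j)=j$. The ordinal $k(\vartheta)$ is the first uncountable ordinal of a level of $K$ and is at least $\vartheta$, so it equals $\vartheta$. The formula for $k(\beta^y_j)$ follows from the absoluteness of $(c_\iota)$.
\item Both hulls are $\od$ from $Y$. By the choice of $Y$, the models $W$ and $M_Y$ have the same subsets of $\bar\eta$. This gives part \ref{su:W}.
\item If $\bar\xi<\bar\lambda$ has cofinality $\omega$ in $W$, then $\xi$ has cofinality $\omega$ in $\hod$ and $\ell_\xi\in X\cap X'$. Apply $k$ and $k'$ to $\ell_\xi$.
\item Both $X'$ and $Y$ contain $H(\eta^{++})$, and they agree up to $\lambda$. So part \ref{su:correct} follows by elementarity.
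\end{prooff}

The hull that is realized higher can compute preimages under the embedding of the other.

\begin{proposition}\label{p:pull}
Suppose that
\begin{assume}
\item $k(p_y)\leq k'(p_z)$,
\item $A\in K_{k'(\beta^z_0)}$ is a set of ordinals.
\end{assume}
Then $e^{-1}[A]\in M_{X'}$.
\end{proposition}
\begin{prooff}
\item Fix $\beta\in X'\cap Z$ above $\beta^z_0$. Put $K':=K_{k'(\beta)}$ and $S:=S_{k'(\beta)}$. Let $\Xi$ and $F$ witness Definition \ref{d:real}.\ref{r:full} for $X'$ at $\beta$. Then $F\in W$. We have $A\in K'$ and $K_{k(\beta^y_0)}\subseteq K'$.

If $\lambda=\vartheta$, then $e$ is the identity and $A\cap\vartheta\in M_{X'}$ by the choice of $F$. So assume that $\lambda>\vartheta$.

\item For $n\in I_\lambda$, let $\chi_n:=\sup e[\bar\lambda_n]$. The sequence $(\chi_n:n\in I_\lambda)$ belongs to $K'$. This is clear if $I_\lambda$ is a singleton. Otherwise, $\chi_n=k(\lambda_n)$ by Definition \ref{d:real}.\ref{r:cof}, and the sequence is a component of $k(q)$.

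\item\label{st:stat} In $W$, the ordinal $\chi_n$ has cofinality $\bar\lambda_n>\vartheta$, and $S\cap\chi_n$ is stationary in $\chi_n$. The reason is that if $i<\bar\lambda_n$ has cofinality $\omega$, then $\sup e[i]=e(i)\in S$.

\item For $v\in\Xi^{<\omega}$, let $S^v:=F^{-1}[\{v\}]\cap\chi_n$. Define a nondecreasing $f_v:\chi_n\to\chi_n$ by
\[f_v(\xi):=\begin{cases}\min(S^v\setminus(\xi+1))&\text{if $S^v$ is cofinal in }\chi_n,\\ \max(\xi,\sup S^v)+1&\text{otherwise.}\end{cases}\]
Since $S^v$ is discrete, none of its elements is closed under $f_v$. So no element of $S\cap\chi_n$ is closed under all of these functions.

\item For $b<\chi_n$, let $D(b)$ be the closure of $\{b\}$ under the functions $f_v$. The ordinal $\sup D(b)$ is closed under all of them. If every $D(b)$ were bounded in $\chi_n$, then $W$ would contain a club in $\chi_n$ missing $S$, contrary to \ref{st:stat}. Let $D_n$ be $D(b)$ for the least $b$ that makes it cofinal.

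\item Let $\iota_n:=\otp(D_n)$. For $i<\iota_n$, let $d_n(i)$ be the supremum of the first $i$ elements of $D_n$. Thus $d_n:\iota_n\to\chi_n$ is continuous, cofinal and in $W$. Put
\[B_n:=\{i<\iota_n: k(s_n)(d_n(i))\in A\}.\]
We claim that $((\iota_n,B_n):n\in I_\lambda)\in M_{X'}$. The elements of $D_n$ are named by finite sequences from $\Xi^{<\omega}$, which we code by elements of $\Xi^{<\omega}$. The induced prewellorder of names, and the set of names whose rank is in $B_n$, are definable over $(K',F)$ uniformly in $n$. So the sequence of these objects lies in $M_{X'}$. It can be decoded there, since $M_{X'}$ is a union of transitive models of $\ZFC^-$.

\item By Lemma \ref{l:sound}, $M_{X'}$ is the union of an increasing $\vartheta$-sequence in $W$ of its own elements, each of which has size $\bar\lambda$ in $M_{X'}$. As $\iota_n$ has $W$-cofinality above $\vartheta$, one of these elements is cofinal in $\iota_n$. Since $\vartheta$ is uncountable and regular in $W$, one element works for all $n\in I_\lambda$.

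So in a sufficiently high $\ZFC^-$ level of $M_{X'}$, each $\iota_n$ has cofinality at most $\bar\lambda$. By Lemma \ref{l:setup}.\ref{su:correct}, this cofinality is regular in $W$, and hence equals $\bar\lambda_n$. Fix in $M_{X'}$ a sequence of increasing, continuous, cofinal maps $h_n:\bar\lambda_n\to\iota_n$.

\item In $W$, we have $d_n(h_n(i))=\sup e[i]$ for club many $i<\bar\lambda_n$. If such an $i$ has cofinality $\omega$, then
\[k(s_n)(d_n(h_n(i)))=k(s_n)(e(i))=e(\bar s_n(i)).\]
Therefore, for all $\xi<\bar\lambda_n$, we have $e(\xi)\in A$ iff the set
\[\{i<\bar\lambda_n:\mathrm{cf}(i)=\omega,\ \bar s_n(i)=\xi,\ h_n(i)\in B_n\}\]
is stationary. By Lemma \ref{l:setup}.\ref{su:correct}, this defines $e^{-1}[A]$ inside a level of $M_{X'}$.
\end{prooff}

\begin{theorem}\label{t:compare}
Suppose that $\lambda$ is rigid and $y,z\in\ps(\eta)\cap\hod$. Then
\[T^y(\lambda)=T^z(\lambda),\quad\text{or}\quad T^y(\lambda)\in X^z(\lambda),\quad\text{or}\quad T^z(\lambda)\in X^y(\lambda).\]
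\end{theorem}
\begin{prooff}
\item We use Notation \ref{n:setup} and write $T^y,T^z$ for the two theories, both of which belong to $Y$. By symmetry, assume that $p:=k(p_y)\leq k'(p_z)$. Let
\[T:=\{\langle j,\varphi,a\rangle:j<\vartheta,\ a\in k(\lambda)^{<\omega},\ K_{c_{\vartheta\cdot p+j+1}}\models\varphi[a,p]\}.\]
By elementarity, $e^{-1}[T]$ is the collapse of $T^y$.

\item\label{st:enough} If $e^{-1}[T]\in M_{X'}$, then $T^y\in X^z(\lambda)$. Indeed, some subset of $\lambda$ in $X'$ then has the same intersection with $Y$ as $T^y$. Both sets belong to $Y$, so they are equal.

\item Suppose that $p<k'(p_z)$. The set $T$ is definable over the level of height $c_{\vartheta\cdot(p+1)}$, and $c_{\vartheta\cdot(p+1)}<k'(\beta^z_0)$. So Proposition \ref{p:pull} and \ref{st:enough} give $T^y\in X^z(\lambda)$.

\item Assume from now on that $p=k'(p_z)$. Then $k(q)=k'(q)$, so $k$ and $k'$ agree on $\lambda$ and on all $\lambda_n$ and $s_n$, regarded as single arguments. Also, $(e')^{-1}[T]$ is the collapse of $T^z$. For $n\in I_\lambda$, put $\chi_n:=\sup e[\bar\lambda_n]$ and $\chi'_n:=\sup e'[\bar\lambda_n]$.

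\item Suppose that $\chi_n=\chi'_n$ for all $n\in I_\lambda$. In $W$, club many $i<\bar\lambda_n$ satisfy $\sup e[i]=\sup e'[i]$. Given $\xi<\bar\lambda_n$, choose such an $i$ of cofinality $\omega$ with $\bar s_n(i)=\xi$. Then $e(i)=e'(i)$, and so
\[e(\xi)=k(s_n)(e(i))=k'(s_n)(e'(i))=e'(\xi).\]
Hence $e=e'$. It follows that $T^y\cap Y=T^z\cap Y$ and $T^y=T^z$.

\item Otherwise, $\lambda=\lambda_n$ is regular by Definition \ref{d:real}.\ref{r:cof}. The situation is symmetric, so assume that $\chi_n<\chi'_n$. Pick $\xi\in Y\cap\lambda$ with $k'(\xi)>\chi_n$. The set $T^z\cap\xi$ lies in $H(\lambda)\cap Y\subseteq X'$.

\item We have $k'(T^z\cap\xi)=T\cap k'(\xi)$. For each $j<\vartheta$, elementarity shows that the two sides contain the same codes with first entry $j$. There are no other first entries, since $k'(\vartheta)=\vartheta$.

\item So $T\cap k'(\xi)\in K_{k'(\beta^z_0)}$, and its preimage under $e$ is all of $e^{-1}[T]$. Proposition \ref{p:pull} and \ref{st:enough} again give $T^y\in X^z(\lambda)$.
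\end{prooff}

Combining this with Lemma \ref{l:sound}, we obtain the form in which comparison will be used.

\begin{corollary}\label{c:inj}
Suppose that $\lambda$ is rigid, $y,z\in\ps(\eta)\cap\hod$ and $\alpha^y(\lambda)=\alpha^z(\lambda)$. Then $y\cap\lambda=z\cap\lambda$.\qed
\end{corollary}

\section{Successors of Singular Cardinals}\label{s:succ}

To apply Corollary \ref{c:inj} at a singular cardinal, we need regular cardinals of $\hod$ that have countable cofinality in $V$.

\begin{theorem}\label{t:succ}
Suppose that $\kappa<\delta$ is a singular strong limit cardinal of cofinality $\omega$ in $\hod$. Then $\kappa^{+\hod}$ has cofinality $\omega$ in $V$.
\end{theorem}
\begin{prooff}
\item Assume otherwise. Then the filter of tails of $\kappa^+$ is countably complete in $V$. By Kunen's theorems, $\hod$ has a countably complete ultrafilter $U$ on $\kappa^+$ that contains all tails. We work in $\hod$, except in the proof of \ref{st:rel}.

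\item\label{st:ssr} \textbf{Claim.} There is a cardinal $\kappa_0\in(\omega_1,\kappa)$ with the following property. For every stationary $b\subseteq[H(\kappa)]^\omega$, there is an injection $e:\kappa_0\to H(\kappa)$, which is the identity on $\omega_1$, such that
\[b^e:=\{x\in[\kappa_0]^\omega:\exists P\in b\ (P\subseteq e[x]\text{ and }P\cap\omega_1=x\cap\omega_1)\}\]
is stationary.
\begin{proof}
We combine arguments of Ketonen \cite{ketonen} and Shelah \cite[Chapter XIII]{shelah98}. Let $i:\hod\to Q$ be the ultrapower by $U$. We have $\sup i[\kappa^+]<i(\kappa^+)$, while $i(\kappa)=\sup i[\kappa]$ is singular in $Q$. So for some $\kappa_0\in(\omega_1,\kappa)$, the model $Q$ has a cofinal subset $A$ of $\sup i[\kappa^+]$ of size less than $i(\kappa_0)$.

Partition $\kappa^+$ into consecutive bounded intervals $J_\alpha$ such that each $i(J_\alpha)$ meets $A$, and let $f$ take the value $\alpha$ on $J_\alpha$. Then $i[\kappa^+]\subseteq i(f)[A]$. Since $|H(\kappa)|=\kappa$, there is in $Q$ an injection $e:i(\kappa_0)\to i(H(\kappa))$ which is the identity on $\omega_1$ and whose range includes $i[H(\kappa)]$.

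By elementarity, it suffices to show that $i(b)^e$ is stationary in $Q$. Let $G\in Q$ be an algebra on $i(\kappa_0)$. Take a countable $N$, elementary in a large rank, which contains $G$, $e$ and $i\rest H(\kappa)$, and for which $P:=N\cap H(\kappa)\in b$. Then $x:=N\cap i(\kappa_0)$ belongs to $Q$ and is closed under $G$. The set $i(P)=i[P]$ witnesses that $x\in i(b)^e$.
\end{proof}

\item Let $\lambda:=(2^{2^{\kappa_0}})^+<\kappa$, and let $S$ be the set of ordinals below $\lambda$ of cofinality $\omega$. Fix $\beta\in Z$ with $H(\kappa)\in K_\beta$. Let $\A$ be a higher level in $Z$, with constants for $H(\kappa)$ and a certificate for $\beta$. Put
\[\X:=\{X\cap H(\kappa):X\prec\A\text{ is countable}\}.\]
For $P,P'\in\X$, say that $P'$ \emph{extends} $P$ iff $P\subseteq P'$ and $P\cap\omega_1=P'\cap\omega_1$.

\item\label{st:rel} \textbf{Claim.} There is a relation $P\Vdash(\varepsilon,a,n)$, for $P\in\X$, $\varepsilon\in P\cap S$ and $a,n<\omega$, such that
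\begin{enumerate}[label=(\roman*)]
\item it is preserved when $P$ is extended,
\item if $\varepsilon\in P\cap S$, then $P'\Vdash(\varepsilon,a,n)$ for some $a,n$ and some $P'$ extending $P$,
\item if $\varepsilon<\varepsilon'$, $P\Vdash(\varepsilon,a,n)$ and $P\Vdash(\varepsilon',a,n)$, then $\varepsilon\leq\ell_{\varepsilon'}(n)$.
\end{enumerate}
\begin{proof}
We work in $V$. Take a large $\theta\in Z$ and a countable $Y\prec K_\theta$ which contains $\A$ and $\lambda$ and satisfies the conclusion of Lemma \ref{l:full} for the set $\X\times S\times\omega\times\omega$. By elementarity, it suffices to define from $Y$ and ordinals a relation satisfying (i)--(iii) on $\X\cap Y$.

Consider the Polish space of all sequences $h=(P_m)$ from $\X\cap Y$ in which each term extends the previous one. Let $X_h:=\hull^\A(\bigcup_mP_m)$. This hull is realized at $\beta$, and $X_h\cap\vartheta=P_0\cap\vartheta$ is an ordinal $\alpha<\vartheta$. Let $r$ be the first real of $K$ coding $\alpha$, and let $X':=\hull^\A(\{r\})$.

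We have $r\in K_{k_{X'}(\beta)}$. On the other hand, $r\notin X_h$, so $r\notin K_{k_{X_h}(\beta)}$ by Definition \ref{d:real}.\ref{r:full}. Hence $k_{X_h}(\beta)<k_{X'}(\beta)$. As $X'$ is countable in $\hod$, the same clause for $X'$ gives an $\od$ function $F:S_{k_{X'}(\beta)}\to\omega$ with discrete fibers. Take the least one.

Write $k$ for $k_{X_h}$. For $\varepsilon\in X_h\cap S$, let $v_h(\varepsilon):=(a,n)$, where $a=F(k(\varepsilon))$ and $n$ is least such that $F$ does not take the value $a$ strictly between $k(\ell_\varepsilon(n))$ and $k(\varepsilon)$. If $\varepsilon<\varepsilon'$ and $v_h(\varepsilon)=v_h(\varepsilon')=(a,n)$, then $\varepsilon\leq\ell_{\varepsilon'}(n)$.

Put $P\Vdash(\varepsilon,a,n)$ iff $v_h(\varepsilon)=(a,n)$ for comeager many $h$ beginning with $P$. Clause (iii) is immediate. Deleting finitely many terms of $h$ does not change $v_h$. This gives (i) and, with the Baire property, (ii).
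\end{proof}

\item\label{st:b} \textbf{Claim.} For each $\varepsilon\in S$, there are $a_\varepsilon$ and $n_\varepsilon$ such that
\[b_\varepsilon:=\{P\in\X:P\Vdash(\varepsilon,a_\varepsilon,n_\varepsilon)\}\]
is stationary.
\begin{proof}
There are only countably many pairs $(a,n)$. So it suffices, given $G:H(\kappa)^{<\omega}\to H(\kappa)$, to find a $G$-closed $P'$ with $P'\Vdash(\varepsilon,a,n)$ for some $a,n$.

Let $(\kappa'_m)$ be an $\omega$-sequence of regular cardinals cofinal in $\kappa$. Take a countable $N$, elementary in a large rank, which contains this sequence, $G$, $\A$ and $\varepsilon$. Then $P:=N\cap H(\kappa)\in\X$. Extend it to $P'$ as in (ii). Each partial function $G\cap H(\kappa'_m)$ belongs to $P$, and $G$ is the union of these functions. Since $P\subseteq P'\prec H(\kappa)$, the set $P'$ is closed under $G$.
\end{proof}

\item For each $\varepsilon\in S$, choose $e_\varepsilon$ for $b_\varepsilon$ by \ref{st:ssr}. There are fewer than $\lambda$ subsets of $[\kappa_0]^\omega$. By Fodor's lemma, there are $\varepsilon<\varepsilon'$ in $S$ at which the tuple
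\[(a_\varepsilon,\ n_\varepsilon,\ \ell_\varepsilon(n_\varepsilon),\ (b_\varepsilon)^{e_\varepsilon})\]
takes the same value $(a,n,\zeta,b^*)$.

\item Take a countable $N$, elementary in a large rank, which contains $\A$, $e_\varepsilon$ and $e_{\varepsilon'}$, and for which $N\cap\kappa_0\in b^*$. Then $N\cap H(\kappa)\in\X$ extends a member of $b_\varepsilon$ and a member of $b_{\varepsilon'}$. By (i) and (iii), we get
\[\varepsilon\leq\ell_{\varepsilon'}(n)=\zeta=\ell_\varepsilon(n)<\varepsilon,\]
a contradiction.
\end{prooff}

\section{\texorpdfstring{The GCH in $\hod$}{The GCH in HOD}}\label{s:gch}

Theorem \ref{t:succ} gives no information about the interval below a cardinal of the form $\kappa^{+\omega}$. For such cardinals, we use a scale.

\begin{proposition}\label{p:pcf}
Suppose that
\begin{assume}
\item $\eta$ and $(\lambda_n)$ are as in Global Assumption \ref{a:eta},
\item $(\lambda_n)$ is strictly increasing and cofinal in $\eta$,
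\item in $\hod$, the product $\prod_n\lambda_n^+$ has a scale of length $\eta^+$ modulo the finite sets.
\end{assume}
Then the map $y\mapsto\alpha^y(\eta)$ is injective on $\ps(\eta)\cap\hod$.
\end{proposition}
\begin{prooff}
\item We work in $\hod$. Let $(f_\alpha:\alpha<\eta^+)$ be the first such scale in $K$. It is definable from $q$. Suppose that $\alpha^y(\eta)=\alpha^z(\eta)$. For $j<\vartheta$, define $g_j\in\prod_n\lambda_n^+$ by
\[g_j(n):=X^y_j(\lambda_n)\cap\lambda_n^+.\]
These functions increase pointwise with $j$, and $\sup_jg_j(n)=\alpha^y(\lambda_n)$.

\item Fix $j$. Since $g_j\in X^y_{j+1}(\eta)$, it is eventually dominated by $f_\alpha$ for some $\alpha<\alpha^y(\eta)=\alpha^z(\eta)$. Then $f_\alpha\in X^z(\eta)=\bigcup_mX^z(\lambda_m)$. Hence $f_\alpha(n)<\alpha^z(\lambda_n)$ for all large $n$.

\item So for each $j$, there is an $n_j$ such that $g_j(n)<\alpha^z(\lambda_n)$ for all $n\geq n_j$. As $\vartheta=\omega_1$, one number $n^*$ equals $n_j$ for cofinally many $j$. It follows that $\alpha^y(\lambda_n)\leq\alpha^z(\lambda_n)$ for all $n\geq n^*$.

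\item By symmetry, $\alpha^y(\lambda_n)=\alpha^z(\lambda_n)$ for all large $n$. Each $\lambda_n$ is rigid, so Corollary \ref{c:inj} gives $y\cap\lambda_n=z\cap\lambda_n$ for these $n$. Thus $y=z$.
\end{prooff}

\begin{theorem}\label{t:below}
$\hod$ satisfies the GCH below $\delta$.
\end{theorem}
\begin{prooff}
\item Suppose that $\eta<\delta$ is the least cardinal at which it fails. By Corollary \ref{c:ch}, $\eta\geq\vartheta$. By Silver's theorem, $\eta$ is regular or has cofinality $\omega$ in $\hod$. The map $y\mapsto\alpha^y(\eta)$ belongs to $\hod$ and takes values below $\eta^+$. So we reach a contradiction once we choose $(\lambda_n)$ for which this map is injective.

\item \textbf{Case 1.} $\eta$ is regular.

Put $\lambda_n:=\eta$ for all $n$. Then $\eta$ is rigid and Corollary \ref{c:inj} applies.

\item \textbf{Case 2.} $\eta$ has cofinality $\omega$ and $\kappa^{+\omega}<\eta$ for all infinite $\kappa<\eta$.

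Choose in $\hod$ a sequence $(\kappa_n)$ of singular cardinals of cofinality $\omega$ which is cofinal in $\eta$. These are strong limits, by the minimality of $\eta$. Put $\lambda_n:=\kappa_n^+$. By Theorem \ref{t:succ}, $\eta$ is rigid, and Corollary \ref{c:inj} applies.

\item \textbf{Case 3.} $\eta=\kappa^{+\omega}$ for some infinite $\kappa$.

Take the sequence given by Shelah's theorem in $\hod$. After discarding finitely many terms, it has the form $(\lambda_n^+)$, where each $\lambda_n$ is regular and above $\vartheta$. Proposition \ref{p:pcf} applies.
\end{prooff}

\begin{proof}[Proof of the Main Theorem]
Let $\eta$ be an infinite cardinal of $\hod$. If $\eta<\delta$, apply Theorem \ref{t:below}. If $\eta\geq\Theta$, then the GCH holds at $\eta$ because $\hod=L[A]$ for some $A\subseteq\Theta$.

Suppose finally that $\delta\leq\eta<\Theta$. The ordinal $\lambda:=(2^\eta)^{\hod}$ is less than $\Theta$, since $\ps(\eta)$ is an image of $\R$. Take $U$ for $\lambda$ from Theorem \ref{f:woodin}.\ref{f:strong}. By Theorem \ref{t:below} and elementarity, $j_U(\hod)$ satisfies the GCH below $j_U(\delta)$, and so at $\eta$. This model has the same subsets of $\lambda$ as $\hod$. Hence $\hod\models2^\eta=\eta^+$.
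\end{proof}

\end{document}
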